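# Index inequalities for smooth surfaces in $\mathbb P^4$

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

We prove two general restrictions on the cohomology table of a smooth complex surface $X\subset\mathbb P^4$. Let $d$ be the degree of $X$, let $s$ be the least degree of a hypersurface containing it, and put $\sigma=\min(s,\lfloor\sqrt d\rfloor)$. The first restriction concerns the irregularity $q=h^2\mathcal J_X$.

**Theorem 0.1.** *Every smooth surface in $\mathbb P^4$ satisfies*
$$q\le 64\,d^2/\sigma^2\qquad\text{and}\qquad q\le 336\,d^{4/3}.$$
*In particular, $q\le 256\,d$ if $s\ge\sqrt d$.*

The second concerns $H^1\mathcal J_X(t)$. Severi [Se] proved that this group vanishes for $t=1$ unless $X$ is a Veronese surface. We treat all $t$ up to a fixed multiple of $\sigma$.

**Theorem 0.2.** *Let $1\le t\le\sigma/1400$.*

*(i) Every section of $\mathcal O_X(t)$ is a quotient $G/G'$ of forms on $\mathbb P^4$, with $G'|_X\ne0$ and $\deg G'<t$.*

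*(ii) If $X$ is cut out as a scheme by forms of degree at most $d/2t$, then $H^1\mathcal J_X(t)=0$.*

The range in (i) is optimal up to the constant (Remark 4.2).

**Corollary 0.3.** *If $\mathcal E$ is a globally generated rank-2 bundle on $\mathbb P^4$ with $c_2>0$, then $H^1\mathcal E^\vee(t)=0$ for all $t\le c_2/(700c_1)$.*

The method of Theorem 0.2 works in every fourfold. For a curve on a polarized surface, the Hodge index theorem gives $C^2\le(\deg C)^2/H^2$. For surfaces in fourfolds, the Hodge–Riemann relations have the wrong sign to give such a bound. Nevertheless:

**Theorem 0.4.** *For each smooth connected fourfold $Y\subset\mathbb P^N$ there is a constant $C_Y$ such that every smooth surface $X\subset Y$ of degree $d$ and sectional genus $\pi$ satisfies*
$$X\cdot X\le\frac53\,\frac{d^2}{\deg Y}+C_Y(\pi+d).$$

Our starting point is the elliptic conic bundle of Abo, Decker and Sasakura [ADS]. It is irregular, it is not quadratically normal, and it is constructed from its cohomology table. This raises the question of how large $q$ can be and how early $H^1_*\mathcal J_X$ can begin.

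In $\mathbb P^5$ the irregularity can grow quadratically: the Segre product of a plane curve and a line has $q\sim d^2/8$. In $\mathbb P^4$, Naie and Reider [NR] study the irregularity for $s\le5$. We know of no published subquadratic bound valid for all smooth surfaces there. Published extensions of Severi's theorem, such as [AO] and [DMS], concern varieties of dimension at least three. The closest predecessor of Theorem 0.4 is the work of Gross [Gr] on bidegrees of surfaces in the four-dimensional quadric.

Neither question is settled completely here. We do not determine the true order of growth of $q$, and we could not remove the hypothesis on the equations in Theorem 0.2 (ii).

Section 1 collects the known results that we use. In Section 2 we prove Theorem 0.1 by applying the Hodge index theorem to the family of secant lines. This imitates the classical argument for correspondences on a curve [Gro]; compare also [RT]. Section 3 bounds the number of sections of the symmetric powers of a conormal bundle. Counting such sections is an idea of Hartshorne [Ha], also used by Bost [Bo]. The new point is a constant smaller than 2. Section 4 deduces the remaining results.

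**Notations 0.5.** Surfaces are smooth, connected and projective over $\mathbb C$. For a surface $X$ we write

- $H$ for the hyperplane class, $d=H^2$ for the degree and $\pi$ for the sectional genus;
- $K$ for the canonical class, $e=c_2(\mathcal T_X)$ and $\chi=\chi(\mathcal O_X)$.

For a rank-2 bundle $\mathcal N$ on $X$ we put $L=c_1(\mathcal N)$, $k=L\cdot H$ and $z=c_2(\mathcal N)$. If $X\subset\mathbb P^4$, then $\mathcal N$ is the normal bundle. It is globally generated, and
$$L=K+5H,\qquad k=2\pi-2+4d,\qquad z=d^2=10d+5H\cdot K+K^2-e.\tag{1}$$

## 1. Classical inequalities

We use the following facts on real divisor classes on a surface ([La], [BFJ]).

**Proposition 1.1.** *Let $D=P+N$ be the Zariski decomposition of a big class.*

*(i) $\operatorname{vol}D=P^2$. The components of $N$ have negative self-intersection. If $N'$ is effective and $D-N'$ is nef, then $N'\ge N$.*

*(ii) If $B$ is nef and $B^2>0$, then $\operatorname{vol}D\le(D\cdot B)^2/B^2$.*

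*(iii) The volume is continuous and vanishes outside the big cone. Its derivative at $D$ in the direction $A$ is $2P\cdot A$.* ∎

By the Bogomolov–Miyaoka–Yau inequality and the classification of surfaces [BHPV], $3e\ge K^2$ unless $X$ is birationally ruled with $q\ge2$. In that case $3e-K^2\ge4-4q$. Since $q\le\pi$, we always have
$$3e-K^2\ge\min(0,4-4\pi).\tag{2}$$

**Lemma 1.2.** *If $X\subset\mathbb P^4$, then $L^2\ge\frac32d^2$ and $k\le2d^2/\sigma$.*

*Proof.* By (1) and (2),
$$2L^2-3d^2=(3e-K^2)+10(\pi-1)+15d\ge0.$$

Roth's theorem [Ro] says that if a general hyperplane section of $X$ lies on a surface of degree $n$ with $n^2<d$, then $X$ lies on a hypersurface of degree $n$. So this section lies on no surface of degree less than $\sigma$. As $d>\sigma(\sigma-1)$, the bound of Gruson and Peskine [GP] gives $2\pi-2\le d^2/\sigma+(\sigma-4)d$. Hence $k\le d^2/\sigma+\sigma d\le2d^2/\sigma$. ∎

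**Proposition 1.3** [BF], [Co]. *If $X\subset\mathbb P^4$, $s\ge2$ and $d>s^2$, then*
$$\chi\ge s\binom{d/s+(s-3)/2}{3}+1-\binom{s-1}{4}-\frac{sd^2}{2}.$$

Braun and Fløystad prove this with the last term replaced by the sum of $\deg-1$ over the sporadic zeros of a general hyperplane section. There are at most $d(s-1)^2/2s$ of these by [EP], and each has degree at most $d-2$ by [GLP]. The three statements are collected in [Co].

**Theorem 1.4** [ELS]. *A prime ideal $\mathfrak p$ of height $c$ in a complex polynomial ring satisfies $\mathfrak p^{(cr)}\subset\mathfrak p^r$ for all $r\ge1$.* ∎

## 2. Secant lines and the irregularity

Let $X\subset\mathbb P^4$ have $q>0$. Then $X$ is nondegenerate, so
$$h:=d^2-4d-H\cdot K=(d-1)(d-2)-2\pi$$
satisfies $0<h\le d(d-1)$. Choose a basis $\omega_1,\dots,\omega_q$ of holomorphic 1-forms with $\int i\,\omega_a\wedge\bar\omega_b\wedge H=\delta_{ab}$. Let $\theta\in H^{1,1}(X,\mathbb R)$ be the class of $\sum i\,\omega_a\wedge\bar\omega_a$. It is nef, and $\theta\cdot H=q$.

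**Proposition 2.1.** *With $u=\theta\cdot(K+4H)$ we have*
$$\frac{2d(d-1)u^2}{h^2}\le q+2\theta^2+\frac{4qu}{h}.$$

*Proof.* Let $T$ be the blow-up of $X\times X$ along the diagonal $\Delta$. Denote by $E$ the exceptional divisor and by $H_1,H_2$ the two pullbacks of $H$. Each point of $T$ determines a line in $\mathbb P^4$. These lines form a $\mathbb P^1$-bundle $\mathbb P(\mathcal U)\to T$, where $\mathcal U^\vee$ has Chern roots $H_1$ and $H_2-E$.

Let $\xi$ be the pullback of the hyperplane class under $\mathbb P(\mathcal U)\to\mathbb P^4$. Since $\xi$ is nef, the Hodge index theorem shows that the form $B(\alpha,\beta)=\xi^3\alpha\beta$ on $H^{1,1}(T,\mathbb R)$ has at most one positive eigenvalue. The push-forward of $\xi^3$ to $T$ is
$$H_1^2+H_1H_2+H_2^2-(H_1+2H_2)E+E^2.$$

For classes $\alpha,\beta,\gamma$ from $X\times X$, the Segre class of $\Delta$ gives
$$E\alpha\beta\gamma=0,\quad E^2\alpha\beta=-\alpha_\Delta\cdot\beta_\Delta,\quad E^3\alpha=K\cdot\alpha_\Delta,\quad E^4=e-K^2,$$
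where the subscript denotes restriction. Therefore
$$\begin{aligned}
B(\alpha,\beta)&=(H_1^2+H_1H_2+H_2^2)\alpha\beta-\alpha_\Delta\cdot\beta_\Delta,\\
B(\alpha,E)&=(K+3H)\cdot\alpha_\Delta,\\
B(E,E)&=-3d-3H\cdot K-K^2+e.
\end{aligned}$$

Put $F=H_1-E$. Then $B(H_1,H_1)=d(d-1)$ and $B(H_1,F)=h$. The double point formula in (1) says exactly that $B(F,F)=0$. Thus $F$ is isotropic and not in the radical of $B$. It follows that $B$ is negative semidefinite on $F^\perp$.

Now consider the real $(1,1)$-class
$$\Pi=\sum_a i\,(p_1^*\omega_a\wedge p_2^*\bar\omega_a+p_2^*\omega_a\wedge p_1^*\bar\omega_a).$$
It lies in $H^1\otimes H^1$ and restricts to $2\theta$ on $\Delta$. We have $\Pi^2H_i^2=0$, and orthonormality gives $\Pi^2H_1H_2=-2q$. Hence
$$B(\Pi,\Pi)=-2q-4\theta^2,\qquad B(\Pi,H_1)=-2q,\qquad B(\Pi,F)=-2u.$$
The class $\Pi+(2u/h)H_1$ lies in $F^\perp$. Its square is nonpositive, which is the assertion. ∎

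**Corollary 2.2.** *The number $r=\theta\cdot L/q$ satisfies $r\ge L^2/2k$. If $r\ge24$, then $q\le3d^2/r^2$.*

*Proof.* The class $L-(L^2/2k)H$ has positive square and meets $L$ positively. So it meets $\theta$ nonnegatively, which proves the first claim.

Suppose $r\ge24$. From $u=q(r-1)$ and $h\le d(d-1)$ we get
$$\frac{2d(d-1)u^2}{h^2}-\frac{4qu}{h}\ge\frac{2q^2(r-1)(r-3)}{d^2}.$$
The Hodge index theorem on $X$ and Lemma 1.2 give
$$2\theta^2\le\frac{2q^2r^2}{L^2}\le\frac{4q^2r^2}{3d^2}.$$
Proposition 2.1 now yields $q\left(\frac23r^2-8r+6\right)\le d^2$, and the bracket is at least $r^2/3$. ∎

*Proof of Theorem 0.1.* We may assume $q>0$, so that $s\ge2$ and $\pi\ge1$. By Lemma 1.2, $r\ge3\sigma/8$. For $\sigma\ge64$ the first inequality follows from Corollary 2.2. For $\sigma<64$ it follows from $q\le\pi\le k/2\le d^2/\sigma$. If $s\ge\sqrt d$, then $\sigma\ge\sqrt d/2$, which gives the linear bound.

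If $d<12s^3$, then $\sigma\ge(d/12)^{1/3}$, so $q\le64\cdot12^{2/3}d^{4/3}\le336\,d^{4/3}$.

Suppose $d\ge12s^3$. Noether's formula, (1) and $H\cdot K\ge-d$ give
$$L^2=6\chi+\tfrac12d^2+20d+\tfrac{15}2H\cdot K\ge6\chi.$$
By Proposition 1.3,
$$L^2\ge s\Big(\frac ds-3\Big)^3-\frac{s^4}4-3sd^2\ge\frac{d^3}{s^2}-6sd^2\ge\frac{d^3}{2s^2}.$$
Here $\sigma=s$, so $k\le2d^2/s$ and $r\ge d/8s$.

If $d\ge192s$, Corollary 2.2 gives $q\le192s^2\le192\,d^{2/3}$. Otherwise $s\le3$ and $d<576$, and then $q\le\pi\le d^2/2\le35\,d^{4/3}$. ∎

## 3. Symmetric powers of a rank-2 bundle

In this section $X$ is any embedded surface and $\mathcal N$ is a globally generated rank-2 bundle with $z>0$.

A general section of $\mathcal N$ has $z$ simple zeros, and it has none on a given curve. There are only countably many irreducible curves of negative self-intersection on $X$. We may therefore fix a section whose zero scheme $Z$ is reduced and meets none of them.

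Let $X'\to X$ be the blow-up of $Z$, with exceptional divisor $E$. Since $\mathcal J_Z(L)$ is a quotient of $\mathcal N$, the class $\eta=L-E$ is nef. In particular $L^2\ge z$. Put
$$\lambda=\max\left(\tfrac12,\ z/L^2\right).$$

**Lemma 3.1.** *Every nef and big real divisor class $M$ on $X$ satisfies*
$$\int_0^\infty\operatorname{vol}(M-cE)\,dc\le\frac{1+\lambda}{3z}\,M^2\,(M\cdot L).$$

*Proof.* Divide $M$ by $\sqrt{M^2}$, and $L,E,\eta$ by $\sqrt z$. Then $M^2=1$ and $E^2=-1$. Write $\ell=M\cdot L$ and $\kappa=L^2$, so that $\ell^2\ge\kappa\ge1/\lambda\ge1$. We must show that the integral $I$ is at most $(1+\lambda)\ell/3$.

Let $\varepsilon>0$ be the smaller root of $\kappa\varepsilon^2-2\ell\varepsilon+1=0$. Put
$$x=\kappa\varepsilon^2\in(0,1],\qquad y=\varepsilon^2\le\lambda x,\qquad g=\frac{1-x}{2\varepsilon},\qquad\Theta=M-\varepsilon L.$$
Then
$$2\varepsilon\ell=1+x,\quad\Theta^2=0,\quad\Theta\cdot M=\varepsilon g,\quad\Theta\cdot\eta=g,\quad\eta^2=\kappa-1.$$
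In particular $\Theta$ lies in the closure of the positive cone of $X$.

We claim that $M-\varepsilon E=\Theta+\varepsilon\eta$ is nef. It is nonnegative on the exceptional curves and on curves of $X$ that miss $Z$. An irreducible curve $C$ that meets $Z$ has $C^2\ge0$. So $\Theta\cdot C\ge0$, while $\eta$ is nonnegative on the strict transform of $C$. This proves the claim.

It follows that $B_a=a\Theta+\varepsilon\eta$ is nef for $0\le a\le1$. Put $D_c=M-cE$. Since $D_c\cdot\eta=\ell-c$, its volume vanishes for $c\ge\ell$. We split $[0,\ell]$ into three intervals.

- On $[0,\varepsilon]$ the class $D_c$ is nef, of volume $1-c^2$. The contribution is $\varepsilon(1-y/3)$.
- On $[\varepsilon,\varepsilon+g]$ write $c=\varepsilon+(1-a)g$. Then $D_c\cdot B_a=B_a^2=a(1-x)+x-y$. By Proposition 1.1 (ii), this number bounds $\operatorname{vol}D_c$. The contribution is at most $g\big((1+x)/2-y\big)$.
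- The interval $[\varepsilon+g,\ell]$ has length $\varepsilon(\kappa-1)$. If $\kappa>1$, testing against $\eta$ gives $\operatorname{vol}D_c\le(\ell-c)^2/(\kappa-1)$. The contribution is at most $(x-y)^2/3\varepsilon$.

Adding these and using $y\le\lambda x$, we obtain
$$6\varepsilon I\le\frac32+\frac{x^2}2+y(3-x)\le(1+\lambda)(1+x)-\Big(\lambda-\frac12\Big)(1-x)^2\le2\varepsilon\ell(1+\lambda).\qquad∎$$

**Theorem 3.2.** *(i) If $H^0(S^j\mathcal N^\vee(m))\ne0$, then $jz\le mk$.*

*(ii) For every integer $\tau\ge0$ with $\tau k<z$,*
$$\limsup_{m\to\infty}\frac{24}{m^4}\sum_{j\ge0}h^0\big(S^j\mathcal N^\vee(m+j\tau)\big)\le(1+\lambda)\frac{d^2}{z}\Big(1-\frac{\tau k}z\Big)^{-4}.$$

*Proof.* The Koszul complex of our section gives exact sequences
$$0\to S^{j-1}\mathcal N^\vee(-L)\to S^j\mathcal N^\vee\to\mathcal J_Z^j\to0.$$
By induction,
$$h^0(S^j\mathcal N^\vee(m))\le\sum_{b+c=j}h^0(X',mH-bL-cE),\tag{3}$$
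where $b,c\ge0$. If $mH-bL-cE$ is effective, intersecting with $\eta$ gives $mk\ge bL^2+cz\ge jz$. This proves (i).

For (ii), first let $\tau=0$. The pairs $(b/m,c/m)$ contributing to (3) lie in a fixed bounded set. The summands are nonincreasing in $b$ and $c$ and nondecreasing in $m$, because $L$, $E$ and $H$ are effective. Cover the bounded set by a rational grid, and bound each summand by its value at the lower left corner of its cell. Letting $m\to\infty$ and then refining the grid shows that the limsup is at most
$$12\int_0^\infty\!\!\int_0^\infty\operatorname{vol}(H-bL-cE)\,dc\,db.\tag{4}$$

Only those $b$ for which $H-bL$ is big contribute. Let $H-bL=P_b+N_b$ be the Zariski decomposition. If $H-bL-cE$ is big with negative part $N'$, then $N'+cE\ge N_b$ by Proposition 1.1 (i). As $N_b$ misses $Z$, we get $N'\ge N_b$. Hence
$$\operatorname{vol}(H-bL-cE)\le\operatorname{vol}(P_b-cE).$$

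Put $\varphi(b)=P_b^2$, so that $\varphi(0)=d$ and $\varphi'=-2P_b\cdot L$. By Lemma 3.1, the expression (4) is at most
$$-\frac{2(1+\lambda)}z\int\varphi\varphi'\,db=(1+\lambda)\frac{d^2}z.$$

For general $\tau$, part (i) shows that every nonzero term has $m+j\tau\le m/(1-\tau k/z)$. Apply the case $\tau=0$ to the integer part of the right-hand side. ∎

**Remark 3.3.** For $\tau=0$, equality occurs at both ends of the range of $\lambda$. The bundle $\mathcal T(-1)$ on $\mathbb P^2$ has $\lambda=1$ and limit $2$. The bundle $\mathcal O(1,0)\oplus\mathcal O(0,1)$ on a quadric has $\lambda=\frac12$ and limit $6$.

## 4. Surfaces in fourfolds

*Proof of Theorem 0.4.* Choose $\tau\ge0$ such that $\mathcal T_Y(\tau)$ is globally generated, and put $\mathcal N=\mathcal N_{X/Y}(\tau)$. Write $\delta=\pi+d$. All implied constants depend only on the embedded fourfold $Y$.

A fixed class of codimension two on $Y$ has degree $O(d)$ on $X$. By adjunction, $k=O(\delta)$. Since $L$ is nef, $L\cdot D=O(\delta)$ for each fixed divisor $D$ on $Y$. The normal sequence therefore gives
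$$L^2=K^2+O(\delta),\qquad z=X\cdot X+O(\delta)=K^2-e+O(\delta).$$
By (2), $z\le\frac23L^2+C\delta$ for a constant $C\ge0$.

If $z\le\tau k$, then $X\cdot X\le O(\delta)$ and we are done. Otherwise $L^2\ge z>0$ and $\lambda\le\frac23+C\delta/z$.

Filter $H^0\mathcal O_Y(m)$ by order of vanishing along $X$. The $j$-th quotient embeds in $H^0(S^j\mathcal N^\vee(m+j\tau))$. By Theorem 3.2,
$$\deg Y\le\frac53\Big(1+\frac{C\delta}z\Big)\frac{d^2}z\Big(1-\frac{\tau k}z\Big)^{-4}.$$
Hence $\frac53d^2/\deg Y\ge z-4\tau k-C\delta=X\cdot X+O(\delta)$. ∎

For $X\subset\mathbb P^4$, Lemma 1.2 gives $(1+\lambda)d^2/z\le\frac53$. We use this twice: first to place the graph of a section on a fourfold, and then to show that this fourfold is birational to $\mathbb P^4$.

**Proposition 4.1.** *Both assertions of Theorem 0.2 hold whenever $t\ge1$ and $700\,tk\le d^2$.*

*Proof.* (i) An equation of $X$ of least degree has a partial derivative that does not vanish on $X$. It thus gives a nonzero section of $\mathcal N^\vee(s)$. By Theorem 3.2 (i), $s\ge d^2/k\ge700t$.

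Let $w\in H^0\mathcal O_X(t)$. Put $A=\mathbb C[x_0,\dots,x_4,y]$ with $\deg y=t$. Let $\mathfrak p$ be the kernel of the map $A\to H^0_*\mathcal O_X$ sending $y$ to $w$. It is a prime of height 3, and it defines the graph $\tilde X$ of $w$ in the total space of $\mathcal O_{\mathbb P^4}(t)$.

*Step 1: a relation of low degree.* The conormal bundle of $\tilde X$ is an extension
$$0\to\mathcal N^\vee\to\tilde{\mathcal N}^\vee\to\mathcal O_X(-t)\to0.$$
So $S^i\tilde{\mathcal N}^\vee(m)$ has a filtration with quotients $S^j\mathcal N^\vee(m-(i-j)t)$, for $0\le j\le i$. By Theorem 3.2, uniformly in $i$,
$$h^0(S^i\tilde{\mathcal N}^\vee(m))\le\sum_jh^0(S^j\mathcal N^\vee(m))\le\Big(\frac53+o(1)\Big)\frac{m^4}{24}.$$

Take $m=30tr$ with $r$ large. Vanishing to order $3r$ along $\tilde X$ imposes at most $(\frac56+o(1))\,m^5/120t$ conditions on $A_m$, while $\dim A_m\sim m^5/120t$. Thus $\mathfrak p^{(3r)}$ has a nonzero element of degree $30tr$. By Theorem 1.4, $\mathfrak p$ has a nonzero homogeneous element of degree at most $30t$.

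Let $\Phi\in\mathfrak p$ be one of least degree $n$. It is irreducible, and it involves $y$ because $n<s$. By minimality, $\Phi_y\notin\mathfrak p$. Put $\tau=n-t=\deg\Phi_y$, so that $0\le\tau\le29t$.

*Step 2: the relation is linear in $y$.* Near a general point of the cone over $\tilde X$, the $x_i$ are local coordinates on $\{\Phi=0\}$. In these coordinates the derivations
$$D_i=\Phi_y\,\partial_{x_i}-\Phi_{x_i}\,\partial_y$$
of the domain $A/(\Phi)$ equal $\Phi_y\,\partial/\partial x_i$. They have degree $\tau-1$.

Suppose $f\in(A/(\Phi))_m$ vanishes to order at least $j$ at the generic point of $\tilde X$. The restrictions of the $D_{i_1}\cdots D_{i_j}f$ to $\tilde X$ are then $\Phi_y^j$ times the $j$-th partial derivatives of $f$. They form a symmetric tensor with entries in $H^0\mathcal O_X(m+j\tau-j)$.

This tensor takes values in the subbundle $S^j(\mathcal N^\vee(1))\subset S^j(\mathcal O_X^5)$ generically, and hence everywhere. So it is a section of $S^j\mathcal N^\vee(m+j\tau)$. It is zero exactly when $f$ vanishes to order greater than $j$. Therefore
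$$\dim(A/(\Phi))_m\le\sum_jh^0(S^j\mathcal N^\vee(m+j\tau)).$$

The left-hand side is asymptotic to $(n/t)\,m^4/24$. By Theorem 3.2,
$$\frac nt\le\frac53\Big(1-\frac{29}{700}\Big)^{-4}<2.$$
Thus $\Phi=G'y-G$ with $\deg G'=\tau<t$, and $G'=\Phi_y$ does not vanish identically on $X$. This proves (i).

(ii) Suppose $w$ is not the restriction of a form. Then $\tau\ge1$, and $G$ and $G'$ are coprime. The curve $X\cap\{G'=0\}$ has degree $\tau d$. It is a subscheme of the complete intersection surface $\Sigma=\{G=G'=0\}$, of degree $\tau(\tau+t)$.

Let $X$ be cut out by forms of degree at most $a$. As $X$ is not a component of $\Sigma$, a general form of degree $a$ through $X$ meets $\Sigma$ properly. Bézout's theorem gives $\tau d\le a\tau(\tau+t)$. Hence $a>d/2t$. ∎

*Proof of Theorem 0.2.* By Lemma 1.2, $700\,tk\le1400\,td^2/\sigma\le d^2$. Apply Proposition 4.1. ∎

*Proof of Corollary 0.3.* A general section of $\mathcal E$ vanishes on a smooth surface $X$, which is connected because any two surfaces in $\mathbb P^4$ meet. It has $d=c_2$ and $k=c_1d$, and it is cut out by forms of degree $c_1$. The Koszul complex gives $H^1\mathcal E^\vee(t)\cong H^1\mathcal J_X(t)$. This group vanishes for $t\le0$, and Proposition 4.1 covers $1\le t\le c_2/(700c_1)$. ∎

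**Remark 4.2.** Let $X$ be the preimage of the Veronese surface under a general morphism $(f_0:\dots:f_4)\colon\mathbb P^4\to\mathbb P^4$ given by forms of degree $t$. Then $X$ is smooth of degree $4t^2$. By flat base change its ideal is generated in degree $3t$, and
$$H^1_*\mathcal J_X\cong\big(\mathbb C[x_0,\dots,x_4]/(f_0,\dots,f_4)\big)(-t).$$
No nonzero form of degree less than $t$ annihilates the generator of this module. So the conclusion of Theorem 0.2 (i) fails for $t=\sigma/2$.

## References

[ADS] H. Abo, W. Decker, N. Sasakura, *An elliptic conic bundle in $\mathbb P^4$ arising from a stable rank-3 vector bundle*, Math. Z. 229 (1998).

[AO] A. Alzati, G. Ottaviani, *A linear bound on the $t$-normality of codimension two subvarieties of $\mathbb P^n$*, J. Reine Angew. Math. 409 (1990).

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact complex surfaces*, Springer, 2004.

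[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[BFJ] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009).

[BF] R. Braun, G. Fløystad, *A bound for the degree of smooth surfaces in $\mathbb P^4$ not of general type*, Compositio Math. 93 (1994).

[Co] M. Cook, *An improved bound for the degree of smooth surfaces in $\mathbb P^4$ not of general type*, Compositio Math. 102 (1996).

[DMS] P. De Poi, E. Mezzetti, J. C. Sierra, *On the quadratic normality and the triple curve of three dimensional subvarieties of $\mathbb P^5$*, arXiv:0811.1515.

[ELS] L. Ein, R. Lazarsfeld, K. Smith, *Uniform bounds and symbolic powers on smooth varieties*, Invent. Math. 144 (2001).

[EP] G. Ellingsrud, C. Peskine, *Sur les surfaces lisses de $\mathbb P^4$*, Invent. Math. 95 (1989).

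[Gr] M. Gross, *The distribution of bidegrees of smooth surfaces in $\mathrm{Gr}(1,\mathbb P^3)$*, Math. Ann. 292 (1992).

[Gro] A. Grothendieck, *Sur une note de Mattuck–Tate*, J. Reine Angew. Math. 200 (1958).

[GLP] L. Gruson, R. Lazarsfeld, C. Peskine, *On a theorem of Castelnuovo, and the equations defining space curves*, Invent. Math. 72 (1983).

[GP] L. Gruson, C. Peskine, *Genre des courbes de l'espace projectif*, Lecture Notes in Math. 687, Springer, 1978.

[Ha] R. Hartshorne, *Cohomological dimension of algebraic varieties*, Ann. of Math. 88 (1968).

[La] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

[NR] D. Naie, I. Reider, *Surfaces in $\mathbb P^4$ lying on small degree hypersurfaces*, arXiv:1609.03706.

[RT] J. Ross, M. Toma, *Hodge–Riemann bilinear relations for Schur classes of ample vector bundles*, Ann. Sci. Éc. Norm. Supér. 56 (2023).

[Ro] L. Roth, *On the projective classification of surfaces*, Proc. London Math. Soc. 42 (1937).

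[Se] F. Severi, *Intorno ai punti doppi impropri di una superficie generale dello spazio a quattro dimensioni, e a' suoi punti tripli apparenti*, Rend. Circ. Mat. Palermo 15 (1901).
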